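# Accessible diffeomorphisms with neutral center: the Bernoulli property with a rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every accessible, conservative $C^2$ partially hyperbolic diffeomorphism with topologically neutral center is Bernoulli, with a polynomial coupling rate. The center may have any dimension, and nothing is assumed about the disintegration of volume along it. Every unstable plaque equidistributes at rate $n^{-1/2-a}$, and Lipschitz observables satisfy the central limit theorem. The main tool is a Poincaré inequality deduced from accessibility.

## 1. Introduction

Throughout, $M$ is a closed connected manifold of dimension $d$, and $f$ is a $C^2$ partially hyperbolic diffeomorphism preserving a probability $m$ with positive continuous density. The center is *neutral* if $\sup_{n\in\mathbb Z}\|Df^n|E^c\|<\infty$. It is *topologically neutral* if for every $\varepsilon>0$ there is $\delta>0$ such that all iterates of a center arc shorter than $\delta$ are shorter than $\varepsilon$.

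### Previous results

Wilkinson asked whether an accessible, center bunched, conservative diffeomorphism with Lyapunov stable center is Bernoulli [RHU, Problem 49].

* Ponce [P, Theorem A] treats $C^{1+}$ maps with an oriented one-dimensional topologically neutral center. Either the center conditionals of $m$ are atomic or supported on Cantor sets, or the center foliation is leafwise absolutely continuous and $f$ is Bernoulli. His proof uses the K-property, which accessibility provides. Ergodicity alone does not suffice, as an Anosov map times an irrational rotation shows. Espitia, Ponce and Varão [EPV] removed the Cantor case, leaving the atomic one.
* Carrasco and Rodriguez Hertz [CRH, Theorem C] state that volume is Bernoulli for conservative $C^2$ center isometries with minimal unstable foliation. They apply the Ornstein–Weiss method to their description of the measure [CRH, Theorem A′], which includes local product structure and a Gibbs property. Section 7 gives an example satisfying their hypotheses in which both properties fail.
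* Rates of mixing are known for special classes. These include Anosov flows [D1], compact group extensions [D2], and perturbations of time-one maps of generic three-dimensional conservative Anosov flows [TZ]. Exponential mixing implies the Bernoulli property [DKR].

### New results

**Theorem 1.** *Let $f$ be accessible, with topologically neutral center of any dimension. There are $a,C>0$ such that the following holds for every $n\ge1$ and every probability $\nu$ on a local unstable leaf with compactly supported Lipschitz density $b$.*

1. *There is a coupling $(y,z)$ of $\nu$ and $m$ with*
$$\mathbb E\max_{n^{1-a}\le i\le n}d(f^iy,f^iz)\le C\operatorname{Lip}(b)\,n^{-a}.$$
2. *For every Lipschitz function $\varphi$,*
$$\Big|\int\varphi\circ f^n\,d\nu-\int\varphi\,dm\Big|\le C\operatorname{Lip}(b)\operatorname{Lip}(\varphi)\,n^{-1/2-a}.$$

*Moreover:*

3. *$(f,m)$ is Bernoulli.*
4. *Lipschitz observables have correlations $O(n^{-1/2-a})$ and satisfy the central limit theorem, possibly with zero variance.*

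**Corollary 2.** *If $f$ is accessible, $\dim E^c=1$ and $\sup_{n\ge0}\|Df^n|E^c\|<\infty$, then $(f,m)$ is Bernoulli.*

For accessible $C^2$ maps, part 3 removes the exceptional cases and the restrictions on dimension and orientation from Ponce's theorem. Part 3 would also follow from Lemma 2.1 and the statement in [CRH]. The proof here needs no product structure, so it covers the example of Section 7. Parts 1, 2 and 4 go beyond the statements of both [P] and [CRH], and to my knowledge they are new even when $\dim E^c=1$. I do not settle Wilkinson's question in regularity $C^{1+\alpha}$, or under one-sided stability beyond Corollary 2.

The main tool is the following inequality. Norms are in $L^2(m)$ unless indicated otherwise.

**Theorem 3.** *For $f$ as in Theorem 1 there is $\kappa\in(0,\frac1{10}]$ with the following property. Fix $A\ge1$ and $\epsilon>0$, and let $h>0$ be small enough. Let $G$, $e\ge0$ and $e'\ge0$ be continuous functions that oscillate by at most $\delta$ on sets of diameter $h^A$. Suppose that*
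$$|G(x)-G(y)|\le e(x)+e(y)\quad\text{for }y\in W^s_1(x)\cup W^u_1(x),$$
$$|G(x)-G(y)|\le e'(x)\quad\text{for }y\in W^c_h(x).$$
*Then*
$$\Big\|G-\int G\,dm\Big\|\le h^{\kappa-1}(\|e\|+\delta)+h^{-\epsilon}\|e'\|.$$

Section 3 shows that the law of $n$ iterates started on an unstable plaque barely changes under center displacements much smaller than $n^{-1/2}$. A martingale argument shows that it changes by about $n^{-1/2}$ along stable and unstable leaves. The gain $h^\kappa$ then forces this law to be nearly independent of the plaque (Section 4). Sections 5 and 6 prove Theorem 3.

## 2. Preliminaries

Fix a smooth metric in which $Df|E^s$ and $Df^{-1}|E^u$ have norm at most $\tau<1$. Fix a small $r_0$, write $W^\sigma_{\rm loc}=W^\sigma_{10r_0}$, and let $m^\sigma$ denote leaf volume.

We use the following standard facts.

* A topologically neutral center implies dynamical coherence [RHU].
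* The invariant bundles and the local stable and unstable leaves are $\theta$-Hölder in the base point, for some $\theta\in(0,1]$.
* The foliations $W^s,W^u$ have uniformly $C^2$ leaves and bounded distortion, and are absolutely continuous with bounded Jacobians.

A neutral or one-dimensional center is center bunched. In that case:

* Stable and unstable holonomies between center leaves are $C^1$, with derivatives continuous in the endpoints [PSW].
* Accessibility implies the K-property [BW].
* If $f$ is accessible, a measurable Riemannian metric on $E^c$ that is invariant under both holonomies on a set of full measure agrees almost everywhere with a continuous holonomy-invariant metric [ASV, Theorem D].

From now on $f$ is as in Theorem 1.

**Lemma 2.1.** *$E^c$ has a continuous Riemannian metric invariant under $Df$ and under both holonomies.*

*Proof.* Suppose $\dim E^c\ge2$. Then the center is neutral. To see this, apply the definition to an arc of length $\delta/2$ that zigzags nearly parallel to a given center vector, in a tiny neighborhood of its base point.

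Pull-back by $f$ therefore has bounded powers on the $L^2$ sections of $\operatorname{Sym}^2(E^c)^*$. By the mean ergodic theorem, the forward and backward averages of the given metric have the same limit. This limit is an invariant metric, and convergence holds almost everywhere along a subsequence. If $y\in W^s(x)$, the derivative of the holonomy from $f^kx$ to $f^ky$ is asymptotically isometric as $k\to\infty$. So the limit is invariant under stable holonomies on a set of full measure. The backward averages give the same for unstable holonomies. Apply [ASV].

Suppose $\dim E^c=1$. Since $f$ is transitive, [BZ, Theorem A] gives a continuous, additive, positive length $\ell^c$ on center arcs, invariant under $f$ and both holonomies. Consider $\varrho(x)=\lim\ell^c(I)/|I|$ as the arc $I$ shrinks to $x\in I$. Apply Lebesgue's theorem to the monotone function defined by $\ell^c$ on a leaf, and to its inverse. The limit exists in $[0,\infty)$ at some point, and in $(0,\infty]$ at some point. The holonomies are $C^1$, so accessibility gives $\varrho\in(0,\infty)$ everywhere. The norm $\varrho\|\cdot\|$ is measurable and has the required invariances. Apply [ASV]. ∎

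Center leaves carry this metric from now on.

**Lemma 2.2.** *$E^u$ is Lipschitz along center leaves. The local leaves of $W^{cs}$ and $W^{cu}$ are Hölder in the base point.*

*Proof.* If $x'\in W^c_t(x)$, the backward orbits of $x$ and $x'$ stay $Ct$-close. The map induced by $f$ on the Grassmann bundle is $C^1$, and an iterate contracts fibers near $E^u$ by $\frac12$. For small $t$, the supremum $\Delta$ of the distances between $E^u(f^{-k}x)$ and $E^u(f^{-k}x')$ therefore satisfies $\Delta\le\frac12\Delta+Ct$.

If $x'\in W^u_t(x)$, the two orbits stay $r_0$-close for $c\log(1/t)$ iterates. Forward iterates of local center-stable leaves stay small. So the images of $x,x'$ under a local center-stable holonomy stay $Cr_0$-close for as long, and hence are $C\tau^{c\log(1/t)}$-close. The case of $W^{cu}$ is symmetric. ∎

Let $\mathcal P$ be a finite partition of small diameter with piecewise smooth boundaries. Put
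$$\xi(x)=\{y\in W^u_{\rm loc}(x):f^{-k}y\in\mathcal P(f^{-k}x)\text{ for all }k\ge0\}.$$
The measurable partitions $f^i\xi$ become coarser as $i$ increases. The conditional measures of $m$ on their atoms have densities with uniformly Lipschitz logarithms. Summing the measures of the $C\tau^k$-neighborhoods of $\partial\mathcal P$ over $k\ge i$ gives
$$m\{x:W^u_{\rm loc}(x)\not\subset(f^i\xi)(x)\}\le C\tau^i.\tag{2.1}$$

## 3. Comparing nearby unstable plaques

Let $n$ be large and put $h=n^{-1/2-\kappa/4}$. A *test function* is a function $\Phi$ with $|\Phi|\le1$ and $\int\Phi\,dm=0$ that is 1-Lipschitz for the metric
$$d_n(y,z)=\max_{0\le i\le n}d(f^iy,f^iz).$$
A *weight at $x$* is a 1-Lipschitz function $b\ge0$ supported in $B(x,2r_0)$. Put
$$I_k(x,b)=\int_{W^u_{\rm loc}(x)}(\Phi\circ f^k)\,b\,dm^u.$$
Every test function has *exponent* $0$. It has *exponent* $\beta>0$ if it is 1-Lipschitz for $d$ and $|I_k(x,b)|\le Ck^{-\beta}$ for all $k\ge1$, $x$ and $b$.

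**Lemma 3.1.** *Fix $T$. Let $\Phi$ have exponent $\beta\le\frac12$, and let $n^{-T}\le t\le h$ and $0\le k\le n$. If $x'\in W^c_t(x)$, or if $d(x,x')\le t^{1/\theta^2}$, then*
$$|I_k(x,b)-I_k(x',b)|\le Ct\,n^{1/2-\beta}\log^2n.$$

*Proof.* Let $\phi$ be the center-stable holonomy from $D=W^u_{\rm loc}(x)$ to $W^u(x')$. For all $y\in D$ and $i\ge0$, the points $f^iy$ and $f^i\phi y$ are $Ct$-close, and so are their unstable spaces. In the first case this follows from $\phi y\in W^c_t(y)$ and Lemma 2.2. In the second it follows from Hölder continuity and the boundedness of $Df^i|E^{cs}$.

Let $J_i$ be the unstable Jacobian of $f^i$, and put
$$\mu=m^u|_D,\qquad\mu'=\phi^{-1}_*m^u,\qquad R_i=J_i/(J_i\circ\phi),\qquad\Delta_i=R_{i+1}-R_i.$$
Then $|\Delta_i|\le C_0tR_i$. The measures $\mu$ and $\mu'$ may be mutually singular.

*Step 1: change of variables.* Call a positive function $u$ on $D$ *$i$-slow* if $u(y)/u(z)=1+O(t)$ whenever $f^iy$ and $f^iz$ are at leaf distance $O(t)$. We claim that for such $u$,
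$$\int ub\,d\mu'=\int uR_i\,\big(b+O(t\tau^i)\big)\big(1+O(t)\big)\,d\mu.\tag{3.1}$$

Let $\psi$ send $f^iy$ to the nearest point of $W^u_{\rm loc}(f^i\phi y)$. This is a $C^1$ map with Jacobian $1+O(t)$, at distance $O(t)$ from $f^i\phi f^{-i}$. It is injective on plaques. Two points with the same image come from orbits that are close at all times $0,\dots,i$, so they lie in one plaque. Hence $\psi$ is injective. By bounded distortion, $\phi_i=f^{-i}\psi f^i$ has Jacobian $R_i(1+O(t))$. The $i$-th iterates of $y$ and $\phi^{-1}\phi_iy$ are at leaf distance $O(t)$. Changing variables by $\phi_i$ gives (3.1).

*Step 2: $R_i$ is almost a martingale.* Choose $L\asymp\log n$ with $\tau^L\le t^2$. Both $\log R_i$ and $\log R_{i+1}$ vary by $O(t^2)$ on sets whose $f^{i+L}$-image lies in a plaque. So $2C_0tR_i$ and $2C_0tR_i+\Delta_i$ are $N$-slow for every $N\ge i+L$.

Apply (3.1) to both functions at times $i+L$ and $N$, and subtract. The terms containing a power of $\tau$ contribute $O(t^2)$, because $R_j\le e^{C_0tj}$. We get
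$$\Big|\int\Delta_i(R_N-R_{i+L})\,b\,d\mu\Big|\le Ct^2\Big(1+\int R_i^2b\,d\mu\Big).$$
Also $|R_j-R_i|\le CtLR_i$ for $i\le j\le i+L$. Therefore, for all $N\ge i$,
$$\Big|\int\Delta_i(R_N-R_i)\,b\,d\mu\Big|\le Ct^2L\Big(1+\int R_i^2b\,d\mu\Big).$$

By telescoping, $(R_N-R_j)^2\le2\sum_{j\le i<N}\Delta_i(R_N-R_i)$. Since $nt^2L\to0$, the case $j=0$ shows inductively that $\int R_N^2b\,d\mu\le C$ for $N\le2n$. Hence
$$\int(R_N-R_j)^2\,b\,d\mu\le Ct^2L(N-j),\qquad0\le j\le N\le2n.\tag{3.2}$$

*Step 3: conclusion.* Take $N=2n$ if $\beta=0$, and $N=k$ if $\beta>0$. The functions $1$ and $2+\Phi\circ f^k\circ\phi$ are $N$-slow. By (3.1),
$$I_k(x',b)-I_k(x,b)=\int(R_N-1)(\Phi\circ f^k)\,b\,d\mu+O(t).$$
If $\beta=0$, (3.2) finishes the proof.

If $\beta>0$, set $R_i=1$ for $i<0$ and write
$$R_k-1=(R_k-R_{k-2L})+\sum_{s=2L,4L,8L,\dots}(R_{k-s}-R_{k-2s}).$$
The first term contributes $O(tL)$. For a term with $s<k$, put $U=(R_{k-s}-R_{k-2s})b$ and $j=k-s+L$. Push the integral forward by $f^j$, and cut it into pieces on single plaques using a fixed Lipschitz partition of unity on $M$.

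Replacing $U\circ f^{-j}$ by a constant on each plaque costs $O(t^2)$ in total. The density of $f^j_*\mu$ has uniformly Lipschitz logarithm, so each piece is then a multiple of some $I_{s-L}(x'',b'')$. The plaques have bounded overlap. By (3.2), the term contributes at most
$$Cs^{-\beta}\int|U|\,d\mu+Ct^2\le Ct\sqrt L\,s^{1/2-\beta}.$$
There are $O(\log n)$ such terms. ∎

## 4. Proof of Theorem 1, assuming Theorem 3

Put $a=\kappa/5$.

**Lemma 4.1.** *If $\Phi$ has exponent $\beta\le\frac12$, then $|I_k(x,b)|\le Cn^{-\beta-a}$ for $n^{1-a}\le k\le n$ and all $x,b$.*

*Proof.* We use De Giorgi's truncation method. Let $b_x=(r_0-d(x,\cdot))_+$, and let $\nu_x$ be the normalization of $b_xm^u$ on $W^u_{\rm loc}(x)$. Put
$$P_k(x)=\int\Phi\circ f^k\,d\nu_x,\qquad Q_i=\mathbb E[\Phi\mid f^i\xi],\qquad Y(i,\lambda)=\|(Q_i-\lambda)_+\|.$$
The estimate of Lemma 3.1 also holds for $P_k$, since the weight and its mass change by $O(t)$. In particular, for $k\le n$ and $y\in W^c_h(x)$,
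$$|P_k(x)-P_k(y)|\le\omega:=Cn^{-\beta-\kappa/4}\log^2n.$$
Fix $\epsilon=\kappa/50$, $T=2+2d/\theta^2$ and $n_1=\lfloor n^{1-\kappa/4}\rfloor$. Let $\ell=\lceil C'\log n\rceil$ with $C'$ large.

*Step 1: the energy estimate.* Atoms of $f^{-\ell}\xi$ have diameter $O(\tau^\ell)$. So for $k\ge\ell$ and almost every $x$,
$$I_k(x,b)=\int_{W^u_{\rm loc}(x)}(Q_{k-\ell}\circ f^k)\,b\,dm^u+O(n^{-T}).\tag{4.1}$$

Fix a level $\lambda$. Put $\psi(s)=(s-\lambda)_+^2$ and $\mathsf B(s,q)=\psi(s)-\psi(q)-\psi'(q)(s-q)$. The function $\mathsf B$ is convex in $s$, and
$$\mathsf B(s,q)\ge\big((s-\lambda)_+-(q-\lambda)_+\big)^2,\qquad\int\mathsf B(Q_i,Q_j)\,dm=Y(i,\lambda)^2-Y(j,\lambda)^2\quad(i\le j).$$

Given $i\le n-n_1$, put $Z^2=Y(i,\lambda)^2-Y(i+n_1,\lambda)^2$. By pigeonhole there is $j\in[i+2\ell,\,i+n_1-2\ell]$ with
$$Y(j-2\ell,\lambda)^2-Y(j+2\ell,\lambda)^2\le C\ell Z^2/n_1.$$

Let $G_k=(P_k-\lambda)_+$ and $|k-j|\le\ell$. By (2.1), $Q_{j+2\ell}\circ f^k$ is constant on the support of $\nu_x$, except for a set of $x$ of measure $O(n^{-2T})$. Use (4.1), Jensen's inequality for $\mathsf B$, and $\int\nu_x\,dm(x)\le Cm$. This gives
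$$\big\|G_k-(Q_{j+2\ell}-\lambda)_+\circ f^k\big\|\le CZ\sqrt{\ell/n_1}+Cn^{-T}.\tag{4.2}$$

Define
$$e=|G_j-G_{j-\ell}\circ f^\ell|+|G_j-G_{j+\ell}\circ f^{-\ell}|+n^{-T}.$$
By (4.2), $\|e\|$ obeys the same bound. By Lemma 3.1, $G_{j-\ell}\circ f^\ell$ varies by at most $n^{-T}$ on stable balls of radius 1. The same holds for $G_{j+\ell}\circ f^{-\ell}$ on unstable balls. So $G_j$ and $e$ satisfy the first hypothesis of Theorem 3.

By Lemma 3.1 again, these functions and the functions $e'$ chosen below oscillate by $O(n^{-T})$ at scale $h^A$, for a fixed large $A$. Since $h^{\kappa-1}n_1^{-1/2}\le Cn^{-\kappa/8}$, Theorem 3 and (4.2) give
$$\operatorname{sd}\big((Q_{j+2\ell}-\lambda)_+\big)\le n^{-\epsilon}Z+n^\epsilon\|e'\|+n^{1-T},\tag{4.3}$$
where sd is the standard deviation.

*Step 2: an $L^2$ bound.* Take $\lambda=-1$ and $e'=\omega$. Then $Z\le\|Q_i\|$, so
$$\|Q_{i+n_1}\|\le n^{-\epsilon}\|Q_i\|+2n^\epsilon\omega.$$
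After a bounded number of steps, $\|Q_i\|\le3n^\epsilon\omega$.

*Step 3: truncation.* Put $\lambda_0=n^{2\epsilon}\omega$, and take $\lambda\ge\lambda_0$ and $i$ at least as large as in Step 2. By Chebyshev's inequality, $(Q_{j+2\ell}-\lambda)_+$ vanishes on a set of measure at least $\frac12$. Its norm is thus at most twice its standard deviation.

We may take $e'=2n^{-2\epsilon}(P_j-\lambda+\lambda_0)_+$. Indeed, if $G_j$ is not constant on $W^c_h(x)$, then $P_j(x)\ge\lambda-\omega$, and so $e'(x)\ge\omega$. Bounding $\|e'\|$ by (4.1), we obtain from (4.3)
$$Y(i+n_1,\lambda)\le Cn^{-\epsilon}\,Y(i,\lambda-\lambda_0)+Cn^{1-T}.$$
After a bounded number of steps, $Y(i,\lambda)\le Cn^{1-T}$ with $i\le Cn_1$ and $\lambda\le C\lambda_0\le Cn^{-\beta-a}$.

*Step 4: a pointwise bound.* By Lemma 3.1, $I_k(\cdot,b)$ varies by $O(1/n)$ on $B(x,n^{-2/\theta^2})$. Average (4.1) over this ball, using $k-\ell\ge i$:
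$$I_k(x,b)\le C\lambda+C/n+Cn^{2d/\theta^2}Y(i,\lambda)\le Cn^{-\beta-a}.$$
The same argument applies to $-\Phi$. ∎

**Parts 1 and 2.** By a partition of unity we may assume that the density of $\nu$ is a multiple of a weight. Apply Lemma 4.1 with $\beta=0$ and $k=\lceil n^{1-a}\rceil$. Kantorovich–Rubinstein duality for $d_n$, applied to $f^k_*\nu$ and $m$, gives part 1.

If $\Phi$ is 1-Lipschitz for $d$, the case $k=n$ of the lemma shows that exponent $\beta\le\frac12$ implies exponent $\beta+a$. Finitely many applications give exponent $\frac12$, and one more gives part 2.

**Part 3.** Almost every conditional measure $m_{\xi(x)}$ is a limit in total variation of measures $\nu$ as in part 1. So there are couplings of $m_{\xi(x)}$ with $m$ for which $\frac1n\sum_{i\le n}\mathbb E\,d(f^iy,f^iz)\to0$. Since $m(\partial\mathcal P)=0$, the $\bar d$-distance between the two laws of $\mathcal P$-names of length $n$ tends to zero.

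The partition $\xi$ refines $\bigvee_{k\ge0}f^k\mathcal P$. By dominated convergence and convexity of $\bar d$, the partition $\mathcal P$ is very weak Bernoulli. Apply this to an increasing sequence of such partitions with diameters tending to zero. Ornstein's theorems [O] show that $(f,m)$ is Bernoulli.

**Part 4.** Let $\varphi$ be Lipschitz with mean zero, and let $i=\lfloor n/2\rfloor$. Cut the conditional measures of $f^i\xi$ into pieces on plaques by a fixed Lipschitz partition of unity. Apply part 2, at time $n-i$, on the plaques contained in an atom. Bound the remaining pieces by (2.1). This gives
$$\big\|\mathbb E[\varphi\circ f^n\mid\xi]\big\|=\big\|\mathbb E[\varphi\circ f^{n-i}\mid f^i\xi]\big\|\le Cn^{-1/2-a}.$$
A Lipschitz function is $O(\tau^i)$-close to an $f^{-i}\xi$-measurable one, so the bound on correlations follows.

Put $\varphi_i=\mathbb E[\varphi\mid f^{-i}\xi]$. The $\xi$-measurable function
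$$\tilde\varphi=\varphi_0+\sum_{i\ge1}(\varphi_i-\varphi_{i-1})\circ f^{-i}$$
differs from $\varphi$ by the coboundary of a bounded function. Its Birkhoff sums therefore satisfy $\sum_nn^{-3/2}\|\mathbb E[S_n\tilde\varphi\mid\xi]\|<\infty$. For an adapted ergodic stationary sequence, this condition implies the central limit theorem [MW]. ∎

**Proof of Corollary 2.** Let $C_1$ be the supremum in the statement. If $\|Df^n|E^c\|\ge1/(2C_1)$ everywhere for all $n\ge0$, the center is neutral and Theorem 1 applies. Otherwise the reverse inequality holds for some $n$ on an open set. A typical orbit then contains disjoint such blocks with positive frequency, and the growth between two blocks is at most $C_1$. So the center exponent is negative. A mixing smooth measure with nonzero exponents is Bernoulli [Pe]. ∎

## 5. The holonomy group

Let $X$ be the universal cover of a center leaf, and fix $o\in X$. A *frame* is a $C^1$ local isometry $p$ from $X$ to a center leaf. It is a covering map. A *marked frame over $x$* is a pair $(p,v)$ with $p(v)=x$. The $C^1$ isometries of $X$ act simply transitively on the marked frames over $x$, by $(p,v)g=(pg,g^{-1}v)$.

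Given $(p,v)$ and $y\in W^s(p(v))$, there is a unique frame $q$ with $q(v)=y$ that is locally $p$ followed by a stable holonomy. Indeed, a stable holonomy between sufficiently close points continues along all center paths of a given length. Applying a high iterate of $f$ reduces to this case, and $X$ is simply connected.

The same argument shows that $q$ depends continuously on the data. It also bounds the stable distance from $p(u)$ to $q(u)$ in terms of $d(u,v)$ and the stable distance at $v$, by a quantity that tends to zero with the latter. When these distances are small,
$$q(u)=W^s_{\rm loc}(p(u))\cap W^{cu}_{\rm loc}(y).\tag{5.1}$$
The unstable case is symmetric.

A *chain* is a finite concatenation of *legs*, each a path in a stable, unstable or center leaf. Chains transport marked frames. A stable or unstable leg changes the frame as above and keeps the mark. A center leg keeps the frame and moves the mark along the lifted path. Transport commutes with the action of isometries.

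For nearby $z,w$, the *bracket* $[z,w]$ is the short chain from $z$ to $w$ made of a stable, a center and an unstable leg, in that order. Its legs have length $O(d(z,w))$. A short leg is itself a bracket.

Let $\mathcal F$ be the set of marked frames reachable by chains from a fixed one. A closed chain takes $(p,v)\in\mathcal F$ to $(p,v)g$, and we call $g$ its *holonomy*. The holonomies form a group $\Gamma$. Those of null-homotopic chains form a normal subgroup $H$ of countable index. Neither group depends on $(p,v)\in\mathcal F$.

**Lemma 5.1.** *$H$ is a connected Lie group and $X$ is a homogeneous Riemannian space of $H$. Let $N$ be the connected subgroup whose Lie algebra $\mathfrak n$ is the last term of the lower central series of $\mathfrak h$. There are a simply connected nilpotent quotient $\pi:H\to\bar H$ and a submersion $\bar\pi:X\to\bar H$ such that*
$$\bar\pi(o)=1,\qquad\bar\pi(gu)=\pi(g)\bar\pi(u),$$
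*and the fibers of $\bar\pi$ are the $N$-orbits.*

*Proof.* Move the mark from $o$ to any $u$ by a center leg, and return from $p(u)$ to $p(o)$ by an $su$-path. This shows that $\Gamma$ is transitive on $X$. A second countable locally compact group acting faithfully and transitively on a connected manifold is a Lie group [MZ]. So $\operatorname{Isom}(X)$ is a Lie group.

Subdivide a null-homotopic chain finely, move its vertices along a null-homotopy, and join them by brackets. This shows that $H$ is path connected. By Yamabe's theorem [G], $H$ is a connected Lie subgroup, possibly not closed. A continuous map from a manifold to $\operatorname{Isom}(X)$ with values in $H$ is continuous into $H$.

The group $H$ has countably many orbits, permuted transitively by $\Gamma$. By Baire's theorem they are open, so $H$ is transitive. A continuous action of a Lie group by $C^1$ maps is $C^1$ [MZ]. Thus $X=H/K$, with an invariant Riemannian metric.

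Stabilizers in $\operatorname{Isom}(X)$ are compact, so $\operatorname{ad}Y$ is semisimple for $Y\in\mathfrak k$. Its image equals the image of each of its powers, and so lies in $\mathfrak n$. Hence $\mathfrak n+\mathfrak k$ is an ideal.

Let $\bar H$ be the quotient of the universal cover $\tilde H$ by the corresponding connected normal subgroup, which is closed. The stabilizer of $o$ in $\tilde H$ is connected because $X$ is simply connected, so it lies in that subgroup. It also contains the kernel of $\tilde H\to H$. Therefore $\pi$ and $\bar\pi(go)=\pi(g)$ are well defined and have the stated properties. ∎

Give $\bar H$ a right-invariant Riemannian metric.

**Lemma 5.2.** *Let $g$ be the holonomy at $(p,v)$ of a closed chain with at most 20 legs, each of length $O(s)$, where $s$ is small. Then $d(v,gv)=O(s^{1+\theta})$.*

*Consequently, inserting such a loop into a null-homotopic closed chain whose marks stay in $B(o,1)$ changes the $\pi$-image of its holonomy by $O(s^{1+\theta})$.*

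*Proof.* Let $p=p_0,\dots,p_k=pg$ be the successive frames. All marks are within $O(s)$ of $v$. So the points $p_i(v)$ form an $su$-path from $z=p(v)$ with legs of length $O(s)$. In a chart, Hölder continuity of the bundles shows that $p_k(v)-z$ is within $O(s^{1+\theta})$ of $E^s_z\oplus E^u_z$. But $p_k(v)=p(gv)$ lies on the local center leaf of $z$, which is transverse to this space. This proves the first claim.

Inserting the loop multiplies the holonomy on the right by $g$, and $d(\pi(g),1)=d(\bar\pi(gv),\bar\pi(v))$. The $\pi$-images involved lie in a fixed compact set, so the second claim follows. ∎

A *triangle* is a closed chain of three brackets, each traversed in either direction. Let $\Sigma_r\subset\bar H$ consist of the $\pi$-images of holonomies of triangles based at some $(q,o)\in\mathcal F$, with vertices within $r$ of $q(o)$. This set is symmetric, and it lies in $B(1,r)$ for small $r$ by Lemma 5.2. The *tails* of a product $\sigma_k\cdots\sigma_1$ are the products $\sigma_i\cdots\sigma_1$.

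**Lemma 5.3.** *For every $Y\in\bar{\mathfrak h}$ and small $r>0$ there are $\sigma_1,\dots,\sigma_k\in\Sigma_r$ and times $0=t_0<\dots<t_k=1$ such that $d(\sigma_i\cdots\sigma_1,\exp tY)<r$ for $t\in[t_{i-1},t_i]$.*

*Proof.* Triangulating null-homotopies shows that $H$ is generated by holonomies of arbitrarily small triangles, based at elements $(q,v)\in\mathcal F$. Choose $g\in H$ with $go=v$. Then $(q,v)g=(qg,o)\in\mathcal F$, and the holonomy changes by conjugation in $H$. So each $\Sigma_r$ generates $\bar H$ modulo commutators.

We now follow Gotô [G]. Let $S_r$ be the closure of the set of products of elements of $\Sigma_r$ with all tails in $B(1,r)$. Both $S_rS_r$ and $S_r^{-1}$ lie in $S_{2r}$. Let $\mathfrak t$ be the set of limits of $m_j\log g_j$, where $m_j\in\mathbb Z$, $g_j\in S_{r_j}$ and $r_j\to0$.

Repeating $|m_j|$ times a product that approximates $g_j^{\pm1}$ proves the lemma for $Y\in\mathfrak t$. It also shows that $\exp Y\in S_r$ if $Y\in\mathfrak t$ and $|Y|<r$. The set $\mathfrak t$ is closed under real multiples. By the Trotter product and commutator formulas, it is a Lie subalgebra.

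Let $\mathfrak t'$ be a complement of $\mathfrak t$. Suppose $\sigma_j\in\Sigma_{r_j}\setminus\exp\mathfrak t$ with $r_j\to0$. Write $\sigma_j=\exp Z_j\exp Y_j$ with small $Y_j\in\mathfrak t$ and $0\ne Z_j\in\mathfrak t'$. Then $\exp Z_j\in S_{r'_j}$ with $r'_j\to0$. A limit point of $Z_j/|Z_j|$ lies in $\mathfrak t\cap\mathfrak t'$, which is impossible.

So $\Sigma_r\subset\exp\mathfrak t$ for some $r$, and $\mathfrak t+[\bar{\mathfrak h},\bar{\mathfrak h}]=\bar{\mathfrak h}$. By nilpotency, $\mathfrak t=\bar{\mathfrak h}$. ∎

## 6. Proof of Theorem 3

Take $\kappa=\theta/10$. We may assume $\epsilon<\kappa$ and $\delta>0$, and we replace $e,e'$ by $e+\delta,e'+\delta$. Put
$$\mathsf E=h^{2\kappa-1}\|e\|+h^{-\epsilon/2}\|e'\|.$$
Since $M$ is compact and connected, it suffices to prove the following. Each $x_0\in M$ has a neighborhood $U$ on which $\|G-c\|_{L^2(U)}=O(h^{-\epsilon/4}\mathsf E)$ for some number $c$. Here and below, neighborhoods and implied constants are independent of $h,G,e,e'$.

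### Step 1. A substitute for absolute continuity

Let $\eta>0$ be small and $L=\lceil A\log h/\log\tau\rceil$. Define Bowen balls
$$\mathcal B^\pm(x,r)=\{y:d(f^{\pm i}x,f^{\pm i}y)<r\text{ for }0\le i\le L\},\qquad\mathcal B=\mathcal B^+\cap\mathcal B^-.$$
Put $\Lambda^u=|\det Df^L|_{E^u}|^{-1}$, $\Lambda^s=|\det Df^{-L}|_{E^s}|^{-1}$ and $\Lambda=\Lambda^u\Lambda^s$. Write $\lesssim$ for inequality up to a factor $C_\eta h^{-C\eta^\theta}$, with $C$ independent of $\eta$. By Hölder continuity, $\Lambda^u$ and $\Lambda^s$ are constant up to such a factor on $\mathcal B^+(x,C\eta)$ and $\mathcal B^-(x,C\eta)$ respectively.

Reach each $y$ near $x$ by a center leg from $x$ to $x_1$, a stable leg to $x_2$, and an unstable leg to $y$. In these coordinates $m$ is comparable to the iterated leaf measure. The conditions
$$x_1\in W^c_r(x),\qquad f^{-L}x_2\in W^s_r(f^{-L}x_1),\qquad f^Ly\in W^u_r(f^Lx_2)$$
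define a subset of $\mathcal B(x,\eta)$ when $r=\eta/C$, and a superset when $r=C\eta$. They imply $d(y,x_1)\le h^A$. Hence
$$\int_{W^c_{\eta/C}(x)}\varphi\,dm^c\lesssim\Lambda(x)^{-1}\int_{\mathcal B(x,\eta)}\varphi\,dm\lesssim\int_{W^c_{C\eta}(x)}\varphi\,dm^c\tag{6.1}$$
for every positive $\varphi$ that varies by a factor at most 4 on sets of diameter $h^A$. This includes $1$, $e^2$, $e'^2$ and $(|G-c|+\delta)^2$.

Let $\bar e(x)$ and $\bar e'(x)$ be the $L^2$ norms of $e$ and $e'$ on $W^c_{5\eta}(x)$. If the stable leg of $[z,w]$ ends at $y$, define
$$\operatorname{err}(z,w)=\bar e(z)+2\bar e(y)+\bar e(w).$$
We claim that for a small enough fixed $\eta$, and for $h\le s\le\eta$,
$$\int\bar e'^{\,2}\,dm\le h^{-\epsilon/2}\|e'\|^2,\qquad\iint_{d(z,w)\le s}\operatorname{err}^2\,dm\,dm\le s^dh^{-\epsilon/2}\|e\|^2.\tag{6.2}$$

By (6.1), $\bar e(y)^2\lesssim\int_{\mathcal B(y,C\eta)}\Lambda^{-1}e^2\,dm$, and likewise for $e'$. The relation $x\in\mathcal B(y,C\eta)$ is symmetric, and $m(\mathcal B(x,C\eta))\lesssim\Lambda(x)$. Fubini's theorem gives the first bound and handles the terms $\bar e(z)$ and $\bar e(w)$.

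For the term $\bar e(y)$, fix $x$ and consider the pairs $(z,w)$ with $d(z,w)\le s$ and $y\in\mathcal B(x,C\eta)$.

* The point $z$ lies in $\mathcal B^+(x,C'\eta)$ and within $Cs$ of $W^c_{\rm loc}(x)$. Integrating along unstable plaques, such points have measure $\lesssim s^{\dim E^s}\Lambda^u(x)$.
* Given $z$, the point $w$ lies in $\mathcal B^-(x,C'\eta)\cap B(z,s)$. Integrating along stable plaques, such points have measure $\lesssim s^{\dim E^{cu}}\Lambda^s(x)$.

So these pairs have measure $\lesssim s^d\Lambda(x)$, and Fubini's theorem proves (6.2).

For frames $p,q$, put $D_r(p,q)=\|G\circ p-G\circ q\|_{L^2(B(o,r))}$. Suppose $[z,w]$ takes $(p,v)$ to $(q,v')$, with $v,v'\in B(o,\eta)$ and $d(z,w)\le\eta$. The hypothesis on $e$ gives
$$D_{4\eta}(p,q)\le\operatorname{err}(z,w).\tag{6.3}$$

### Step 2. A base frame

Put $\varsigma=h^{\epsilon/(2d)}$. By (6.2) we can choose $z_h\in B(x_0,\varsigma)$ with
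$$\bar e'(z_h)=O(\mathsf E),\qquad\int_{B(z_h,\eta)}\big(\operatorname{err}(z_h,w)^2+\operatorname{err}(w,z_h)^2\big)\,dm(w)\le Ch^{-\epsilon}\|e\|^2.\tag{6.4}$$

We shall use random brackets of three kinds, always with endpoints within $\eta$ of each other.

* The endpoints have joint density $O(\varsigma^{-2d})$.
* One endpoint is $z_h$ and the other has density $O(\varsigma^{-d})$.
* The endpoints are within $s\in[h,\eta]$ of each other and have joint density $O(\varsigma^{-d}s^{-d})$.

In all three cases,
$$\mathbb E\operatorname{err}^2\le Ch^{-2\epsilon}\|e\|^2.\tag{6.5}$$

By accessibility there is $(p,o)\in\mathcal F$ over $x_0$. Transport it along $[x_0,z_h]$ to $(p_h,v_h)$. Put
$$F=G\circ p_h,\qquad\rho_r(g)=D_r(p_h,p_hg).$$
Isometries preserve volume on $X$. So if every tail of the product moves $o$ by at most $\eta$,
$$\rho_r(g_k\cdots g_1)\le\sum_i\rho_{r+\eta}(g_i).\tag{6.6}$$
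Similarly $\rho_r(g^{-1})\le\rho_{r+\eta}(g)$ if $d(o,go)\le\eta$. The hypothesis on $e'$ and (6.4) give
$$\rho_{4\eta}(g)=O(\mathsf E)\quad\text{if }d_H(g,1)=o(h).\tag{6.7}$$

### Step 3. $F$ is almost constant on $N$-orbits

*Claim. There are $\alpha>0$ and a neighborhood $V$ of $1$ in $H$ such that each $g\in V$ is within $h^\alpha$ of some $g'\in H$ with $\rho_{4\eta}(g')\le Ch^{-\epsilon}\|e\|$.*

Consider null-homotopic polygons at $x_0$ made of $k$ brackets, with consecutive vertices at distance at most $r_0$. They form a compact family, and as $k$ varies their holonomies at $(p,o)$ exhaust $H$. By Baire's theorem and concatenation, for some $k$ these holonomies cover a neighborhood $V$ of $1$. Shrink $V$ so that its elements move $o$ by much less than $\eta$.

Given $g\in V$, evaluate the successive frames of its polygon at $o$. This gives an $su$-path of bounded length taking $(p,o)$ to $(pg,o)$. Close it by a short center leg, and subdivide it into a bounded number of legs shorter than $\eta/2$. The resulting chain has holonomy $g$, and its marks stay in $B(o,\eta/2)$.

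Move its base point to $z_h$. Move the other vertices independently and uniformly within distance $\varsigma$, and join the new vertices by brackets. By (6.3) and (6.5), some outcome has holonomy $g'$ at $(p_h,v_h)$ with the required bound on $\rho_{4\eta}$.

Moving the vertices gradually gives a path $g_t$ in $H$ from $g$ to $g'$. By (5.1) and Lemma 2.2, the frames on $B(o,4\eta)$ depend Hölder continuously on the vertices. So $d(g_tu,gu)\le C\varsigma^{\theta'}$ on $B(o,\eta)$, for some $\theta'>0$. The action of $H$ is faithful and analytic, so near $1$ the distance in $H$ is bounded by a multiple of the maximal displacement on $B(o,\eta)$. Applied along the path $g^{-1}g_t$, this proves the claim.

We now refine by commutators, as in the Solovay–Kitaev argument (compare [D2]). Let $j_0=\dim H+1$ and $\zeta=h^{\min(\alpha,1/j_0)/2}$. For a basis $(Y_i)$ of $\mathfrak h$, the claim gives elements $a_i=\exp(\zeta Y_i+o(\zeta))$ with
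$$\rho_{3\eta}(a_i^{\pm1})\le Ch^{-\epsilon}\|e\|.$$

For fixed $j\ge j_0$, the iterated commutators of $j$ of the $a_i$ lie in $N$. They have the form $\exp(\zeta^j(Z+o(1)))$, where the corresponding Lie brackets $Z$ span $\mathfrak n$. So if $g\in N$ is near $1$ and $|\log g|\ge C\zeta^j$, right multiplication by one of these commutators or its inverse reduces $|\log g|$ by at least $\zeta^j/C$.

Do this successively for $j=j_0,\dots,j_1$, where $j_1$ is fixed with $\zeta^{j_1}\le h^2$. Every $g$ in a fixed small neighborhood of $1$ in $N$ is then an element $O(h^2)$-close to $1$ times a word in the $a_i^{\pm1}$. The word has length $O(\zeta^{-j_0})=O(h^{-1/2})$, and all its tails are near $1$. By (6.6) and (6.7), $\rho_{2\eta}(g)=O(\mathsf E)$.

Average the square of this estimate over $g$, using Haar measure on $N$. The map $g\mapsto gu$ is a submersion onto the fiber of $\bar\pi$ through $u$. Let $\bar F$ be the average of $F$ over fibers in a small product chart for $\bar\pi$. We obtain, for some $\eta_1\in(0,\eta)$,
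$$\|F-\bar F\circ\bar\pi\|_{L^2(B(o,2\eta_1))}=O(\mathsf E).\tag{6.8}$$
For a small ball $\bar U$ about $1$ in $\bar H$, put $\bar\rho(\bar g)=\|\bar F(\bar g\,\cdot)-\bar F\|_{L^2(\bar U)}$, using Haar measure. Then
$$\bar\rho(\pi g)\le C\rho_\eta(g)+O(\mathsf E)\quad\text{if }g\in H\text{ and }d(o,go)\le\eta_1.\tag{6.9}$$

### Step 4. Continuous paths of almost symmetries

*Claim. Let $r$ be small and fix $\sigma\in\Sigma_r$. For small $h$ there is a continuous path $c:[0,1]\to B(1,Cr)\subset\bar H$ with*
$$c(0)=1,\qquad d(c(1),\sigma)=o(1),\qquad\sup_t\bar\rho(c(t))=O(\mathsf E).$$
*Here $C$ is independent of $r$ and $\sigma$, while the other implied constants may depend on them.*

This is the source of the gain $h^\kappa$. By Lemma 5.2, we can sweep out a disc using far fewer than $h^{-2}$ cells, each with holonomy $o(h)$ in $\bar H$.

*A random grid.* Let $\sigma$ come from a triangle $\gamma$ based at $(q,o)$. In a chart, take a $Cr$-Lipschitz map $\Theta:[0,1]^2\to\mathbb R^d$ whose boundary, starting at the origin, is $\gamma$. Choose $s=2^{-k}\asymp h^{1-\theta/3}$, so that $s^{1+\theta}=o(h)$. For $\mathbf i\in s\mathbb Z^2\cap[0,1]^2$, put
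$$z_{\mathbf i}=\Theta(\mathbf i)+\varsigma\omega+rs\,\omega_{\mathbf i},$$
where $\omega$ and the $\omega_{\mathbf i}$ are independent and uniform in the unit ball. Put one bracket on each grid edge. Each has length $O(rs)$ and satisfies (6.5).

For a dyadic square $\square$ of the grid, let $\operatorname{err}(\square)$ be the sum of err over its boundary edges. There are $4^j$ squares with $4\cdot2^{k-j}$ boundary edges, for $0\le j\le k$. By Cauchy–Schwarz,
$$\mathbb E\sum_\square\operatorname{err}(\square)^2\le Ck\,s^{-2}h^{-2\epsilon}\|e\|^2.$$

Also fix an $su$-path taking $(p,o)$ to $(q,o)$, obtained by evaluating at $o$ the frames of any chain between them. Subdivide and perturb it as in Step 3, so that it runs from $z_h$ to $z_{\mathbf 0}$. It takes $(p_h,v_h)$ to a marked frame $(q_h,u_h)$ that tends to $(q,o)$. Choose an outcome with
$$D_{4\eta}(p_h,q_h)=O(\mathsf E),\qquad k\max_\square\operatorname{err}(\square)\le Ck^{3/2}s^{-1}h^{-\epsilon}\|e\|=O(\mathsf E).$$
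The last equality holds because $\theta/3-\epsilon>2\kappa$.

*The sweep.* Order the cells recursively by quadrants: lower left, lower right, upper left, upper right. The first $i$ cells form a staircase region, which is a union of at most $3k$ dyadic squares. Its boundary is a closed chain at $z_{\mathbf 0}$ of length at most $Cr$. Let $g_i\in H$ be its holonomy at $(q_h,u_h)$.

All marks stay within $Cr$ of $o$. Each boundary edge of the staircase lies on the boundary of one of those dyadic squares. So (6.3) gives $D_{4\eta}(q_h,q_hg_i)=O(\mathsf E)$, and hence
$$\rho_\eta(g_i)\le2D_{4\eta}(p_h,q_h)+D_{4\eta}(q_h,q_hg_i)=O(\mathsf E).$$

Consecutive chains differ by the insertion of one cell. By Lemma 5.2, $d(\pi g_i,\pi g_{i+1})=o(h)$. Let $c$ join the points $\pi g_i$ by geodesics. Each point of $c$ is $\pi(gg_i)$ for some $g$ with $d_H(g,1)=o(h)$. So (6.6), (6.7) and (6.9) give $\bar\rho(c(t))=O(\mathsf E)$.

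*The endpoint.* Start from the boundary chain of the whole grid. Replace consecutive pairs of brackets by single brackets, and repeat until the parameter spacing is comparable to $\varsigma$. At spacing $s'$ there are $O(1/s')$ replacements. By Lemma 5.2, each changes the $\pi$-image of the holonomy by $O(s'^{\,1+\theta})$. The total change is $O(\varsigma^\theta)$.

The remaining vertices are within $O(\varsigma)$ of the corresponding points of $\gamma$. Crossing a ladder of $O(1/\varsigma)$ loops of size $O(\varsigma)$ turns the chain into $\gamma$, at a further cost $O(\varsigma^\theta)$. The resulting holonomy is that of $\gamma$ at a marked frame tending to $(q,o)$. Since $\pi(g)=\bar\pi(go)$, its $\pi$-image tends to $\sigma$. This proves the claim.

### Step 5. Conclusion

Choose a basis $Y_1,\dots,Y_l$ of $\bar{\mathfrak h}$ so small that
$$\Psi(t)=\exp(t_1Y_1)\cdots\exp(t_lY_l)$$
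embeds $[-1,1]^l$ in a neighborhood of $1$ much smaller than $\bar U$. Apply Lemma 5.3 to each $\pm Y_i$, with a small fixed $r$. Replace each step $\sigma$ by its path from Step 4, multiplied on the right by the endpoint already reached.

This gives continuous curves $c_i:[-1,1]\to\bar H$ that are uniformly $Cr$-close to $t\mapsto\exp tY_i$. If $r$ is small enough, Brouwer's theorem shows that the products $c_1(t_1)\cdots c_l(t_l)$ cover $\Psi([-\frac12,\frac12]^l)$.

Each of these products has a bounded number of factors with $\bar\rho=O(\mathsf E)$, and all its tails are near $1$. By the analogue of (6.6) in $\bar H$,
$$\|\bar F(\bar g\,\cdot)-\bar F\|_{L^2(\bar U')}=O(\mathsf E)$$
for all $\bar g$ in a fixed neighborhood of $1$, where $\bar U'$ is a smaller ball. Integrating the square over $\bar g$ shows that $\bar F$ is $O(\mathsf E)$-close to a number $c$ in $L^2$ near $1$. This is automatic if $\bar H$ is trivial. By (6.8), for some $\eta_2>0$,
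$$\|F-c\|_{L^2(B(o,\eta_2))}=O(\mathsf E).$$

For $w$ in a small fixed ball $U'$ about $x_0$, apply (6.3) to $[z_h,w]$:
$$\|G-c\|_{L^2(W^c_{\eta_2/2}(w))}\le O(\mathsf E)+\operatorname{err}(z_h,w).$$
Put $\varphi=(|G-c|+\delta)^2$, and let $U$ be the ball of half the radius of $U'$. Use (6.1) with a new, much smaller radius $\eta'$ in place of $\eta$. By the symmetry of Bowen balls and (6.4),
$$\int_U\varphi\,dm\lesssim\int_{U'}\Lambda(w)^{-1}\int_{\mathcal B(w,\eta')}\varphi\,dm\,dm(w)\lesssim\int_{U'}\int_{W^c_{\eta_2/2}(w)}\varphi\,dm^c\,dm(w)=O(\mathsf E^2).$$
For $\eta'$ small, the factor lost is at most $h^{-\epsilon/2}$. This proves Theorem 3. ∎

## 7. An example without product structure

Let $A$ be a hyperbolic automorphism of $\mathbb T^2$. Let $(g_t)_{t\in\mathbb T}$ be a smooth loop of area-preserving diffeomorphisms, $C^1$-close to the constant loop $A$. Assume that $g_t(0)=0$ and that the unstable eigenvalue of $Dg_t(0)$ is not constant in $t$. Choose a smooth, $C^1$-small function $\psi$ with $\psi(0)=0$ such that $(x,t)\mapsto(Ax,t+\psi(x))$ is accessible, as it is for generic $\psi$. Define
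$$f(x,y,t)=(Ax,\ g_t(y),\ t+\psi(x))\quad\text{on }\mathbb T^2\times\mathbb T^2\times\mathbb T.$$

This map preserves volume and is partially hyperbolic with one-dimensional center. The norm $|dt|$ on $E^c$ is invariant, so $f$ is a center isometry. Each $y$-torus lies in one accessibility class, and $su$-paths of the $(x,t)$-factor lift. So $f$ is accessible and Theorem 1 applies. By part 2 of that theorem, the unstable foliation is minimal.

Let $\phi_s$ be the continuous flow along center leaves with unit speed in $t$. It commutes with $f$. We show that it does not preserve $m$. If it did, it would preserve the local entropy, that is, the exponential decay rate of the measure of forward Bowen balls, in the limit of small radius. At the fixed point $(0,0,t)$ this rate is the logarithm of the unstable Jacobian. These fixed points form one orbit of the flow, and their Jacobians are not all equal.

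The Gibbs property for the unstable Jacobian also fails at these points. Indeed, a Bowen ball at $(0,0,t)$ contains the Bowen balls of half the radius at all nearby points $(0,0,t')$.

Finally, suppose that $m$ were locally equivalent to a product of measures on an unstable plaque and a center-stable plaque. For almost every nearby pair $(z,w)$, both $z$ and the point $W^{cs}_{\rm loc}(z)\cap W^u_{\rm loc}(w)$ would be forward generic for $m$. The latter point is generic for $(\phi_s)_*m$, where $s$ is the signed length of the center leg of $[z,w]$. So $(\phi_s)_*m=m$ for a dense set of $s$ in an interval, and hence for all $s$. This is a contradiction.

The same argument with generic points shows that neither $W^c$ nor $W^{cs}$ is leafwise absolutely continuous. So this example falls in the case that [P] leaves open.
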